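\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\n{\mathbf{n}}
\def\Lk{\mathfrak{L}_k}
\def\Hm{\mathcal{H}^{n-1}}
\def\Ob{\overline{O}}
\def\dnu{\,\mathrm{d}\nu}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Minimal partitions with many cells]{On spectral minimal partitions with many cells: uniform estimates for the eigenfunctions, the cells and the Aharonov--Bohm poles}
\author{Claude}
\date{Autonomous unpublished manuscript}
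\maketitle

\begin{abstract}
We study, as $k\to\infty$, the $k$-partitions of a regular domain of $\R^n$ which minimize the largest first Dirichlet eigenvalue. In the plane they are nodal partitions of Aharonov--Bohm operators with a growing number of poles. We prove that the associated eigenfunction is doubling, with a constant independent of $k$. Every cell is comparable to a ball of radius $k^{-1/n}$ and has a bounded number of neighbors. The interface has measure of order $k^{1/n}$, which is the analogue of Yau's conjecture. The cells obey a Weyl law with a remainder of surface order, down to the scale of a single cell. The proof combines a frequency formula with the uniform ellipticity of the averaged stress tensor.
\end{abstract}

\section{Introduction}

This paper concerns spectral minimal partitions with a large number of cells. In the plane such partitions are described by the Aharonov--Bohm operators
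\begin{equation}\label{eq:AB}
(i\nabla+A_X)^2,\qquad A_X(x)=\sum_{a\in X}\frac{(x-a)^\perp}{2|x-a|^2},
\end{equation}
where $X$ is a finite set of poles. This description motivates the study of a moving pole in \cite{BNNT,NNT}. In \cite{NNT}, Noris, Nys and Terracini control an Almgren-type frequency while one pole approaches the boundary. For a minimal partition the number of poles grows with the number of cells, and the estimates have to be uniform in that number too.

Unless otherwise stated, $\Omega\subset\R^n$, $n\ge2$, is open, bounded, connected and of class $C^2$. We write $\lambda_1(D)$ for the first Dirichlet eigenvalue of $D$.

\begin{definition}
A $k$-partition of $\Omega$ is a family of disjoint, nonempty, connected open sets $D_1,\dots,D_k\subset\Omega$, called cells. It is minimal if $\max_i\lambda_1(D_i)$ takes its least possible value, which we denote by $\Lk=\Lk(\Omega)$.
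\end{definition}

Minimal partitions exist, and all their cells have eigenvalue $\lambda=\Lk$. The positive first eigenfunctions $u_i$, extended by zero, can be normalized so that
\begin{equation}\label{eq:S}
-\Delta u_i\le\lambda u_i,\qquad
-\Delta\Big(u_i-\sum_{l\ne i}u_l\Big)\ge\lambda\Big(u_i-\sum_{l\ne i}u_l\Big)\qquad\text{in }\Omega ,
\end{equation}
see Section \ref{sec:prelim}. We always use this normalization and write $u=(u_1,\dots,u_k)$. We identify $D_i$ with $\{u_i>0\}$, from which it differs by a set of zero capacity. The interface is $N=\{x\in\Omega:u(x)=0\}$, and the wavelength is
\[
\ell=\Lk^{-1/2}.
\]
The Faber--Krahn inequality and a comparison with cubes show that $\ell$ is of order $k^{-1/n}$. The link with \eqref{eq:AB} is the following.

\begin{theorem}[\cite{HHT,HH13}]\label{thm:magnetic}
Let $\Omega\subset\R^2$ be smooth and simply connected. The interface of a minimal $k$-partition is a finite union of arcs. Let $X$ be the set of interior points where an odd number of them meet. Then $\Lk$ is the $k$-th Dirichlet eigenvalue of \eqref{eq:AB}, and the cells are the nodal domains of a corresponding eigenfunction.
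\end{theorem}

Non-nodal minimal partitions have been identified only in special cases, such as three cells in the disk \cite{Sun}. For large $k$ the central problem is the hexagonal conjecture \cite{CL07,HH15}. It predicts that a planar minimal partition resembles a honeycomb, and that $|\Omega|\Lk/k$ tends to the first eigenvalue of the regular hexagon of unit area. The hexagonal bound is known for convex polygonal cells \cite{Li}, see also \cite{BFVV}, but minimizers are not known to be of this kind.

Much less is known about the minimizers themselves. B\'erard and Helffer \cite{BH} bound the length of $N$ from below by $c\sqrt k$, and Helffer \cite{H} shows that there are at least $ck$ poles. The regularity theory of \cite{CTV,CL08,TT} applies to each fixed $k$. Cen \cite{Cen} obtains convergence rates in the plane by way of a functional which is a sum over the cells. To our knowledge, it has not been excluded that $u$ is exponentially localized, that some cells are long, or that $N$ is much longer than a honeycomb. One difficulty is that the masses $\int u_i^2$ are Lagrange multipliers, with no a priori bound on their ratios.

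Our first main result is the following.

\begin{theorem}\label{thm:doubling}
There exist $k_0$ and $C$, depending only on $\Omega$, such that every minimal $k$-partition with $k\ge k_0$ satisfies
\[
\int_{B_{2r}(x)}|u|^2\le C\int_{B_r(x)}|u|^2\qquad\text{for all }x\in\overline\Omega,\ r>0 .
\]
\end{theorem}

For Laplace eigenfunctions the corresponding constant is $e^{C\sqrt\lambda}$ \cite{DF}, and this is sharp on the disk. Theorem \ref{thm:doubling} says in particular that $u$ has bounded order of vanishing, and that every fixed ball carries a fixed fraction of its mass. Our second main result describes the geometry of the partition.

\begin{theorem}\label{thm:cells}
There exist $k_0$ and $C$, depending only on $\Omega$, such that every minimal $k$-partition with $k\ge k_0$ has the following properties.
\begin{itemize}
\item[(i)] Every cell contains a ball of radius $\ell/C$ and has diameter at most $C\ell$.
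\item[(ii)] Every ball of radius $\ell$ meets at most $C$ cells.
\item[(iii)] If $x\in\overline\Omega$ and $C\ell\le r\le\diam\Omega$, then
\[
\frac{r^n}{C\ell}\le\Hm(N\cap B_r(x))\le\frac{Cr^n}{\ell}.
\]
\end{itemize}
In particular each cell has a bounded number of neighbors, and $\Hm(N)$ is of order $k^{1/n}$.
\end{theorem}

These bounds allow us to count cells precisely. For a bounded open set $E$, let $\mathcal N(E,\lambda)$ be the largest number of disjoint open subsets of $E$ with first eigenvalue at most $\lambda$.

\begin{theorem}\label{thm:weyl}
There exist $\gamma_n,C_n>0$ such that, for every bounded open set $E\subset\R^n$ and every $\lambda>0$,
\begin{equation}\label{eq:weyl}
\big|\mathcal N(E,\lambda)-\gamma_n|E|\lambda^{n/2}\big|\le C_n\lambda^{n/2}\,\big|\{x\in\R^n:\dist(x,\partial E)<\lambda^{-1/2}\}\big| .
\end{equation}
Hence $\Lk(\Omega)=(k/(\gamma_n|\Omega|))^{2/n}+O(k^{1/n})$ for every bounded Lipschitz domain. In the setting of Theorem \ref{thm:cells}, the number of cells meeting an open set $E\subset\Omega$ also satisfies \eqref{eq:weyl}, with $\lambda=\Lk$ and a constant depending on $\Omega$.
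\end{theorem}

\begin{corollary}\label{cor:poles}
In the setting of Theorem \ref{thm:magnetic}, there exist $k_0$ and $C$ such that, for $k\ge k_0$, $x\in\overline\Omega$ and $C\ell\le r\le\diam\Omega$, the number of poles in $B_r(x)$ lies between $r^2/(C\ell^2)$ and $Cr^2/\ell^2$.
\end{corollary}

\begin{remark}
(i) We do not prove the hexagonal conjecture, since the value of $\gamma_2$ remains undetermined. We prove that minimizers have the size, the bounded combinatorics and the even distribution which it predicts. \\
(ii) Several constants are obtained by compactness and are not explicit. \\
(iii) Theorems \ref{thm:doubling} and \ref{thm:cells} do not cover domains with corners.
\end{remark}

The starting point is that $u$ cannot be almost invariant in one direction. Otherwise a long tube would meet few cells, and we could replace them by a larger number of balls. Consequently the stress tensor of $u$, which is divergence free, becomes uniformly elliptic after averaging, and its trace is doubling. To bound the diameters we use the second variation. We show that a function on a long cell extends to a pressure field which is almost in equilibrium, and that such a field is almost constant.

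Several tools are borrowed. The doubling of elliptic adjoint solutions comes from Fabes and Stroock \cite{FS}. The shift of the center in Lemma \ref{lem:small} follows \cite{LMNN}. Lemma \ref{lem:clean} is a version, uniform in $k$, of the clean-up lemma of \cite{CKL}. The covering argument of Section \ref{sec:blowup} follows \cite{HHL}. Exchange arguments give equidistribution in other variational problems, see \cite{ACO}, and the appendix uses a commutator estimate in the manner of DiPerna and Lions.

The paper is organized as follows. Section \ref{sec:prelim} collects the optimality conditions. Section \ref{sec:freq} contains the frequency formula, and Section \ref{sec:doubling} the proof of Theorem \ref{thm:doubling}. Theorem \ref{thm:cells} is proved in Sections \ref{sec:blowup} and \ref{sec:diam}. In Section \ref{sec:count} we prove Theorem \ref{thm:weyl} and Corollary \ref{cor:poles}. Appendix \ref{app} contains a constancy lemma.

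\section{Preliminaries}\label{sec:prelim}

We use two known results, valid in every dimension.

\begin{proposition}[{\cite{CTV,CL08}, \cite[Theorem 1.1 and Section 8]{TT}}]\label{prop:reg}
Let $W\subset\R^n$ be open and connected, and let $\lambda\ge0$. Let $v_1,\dots,v_m\in H^1_{loc}(W)$ be nonnegative, not all zero, with $v_iv_l=0$ for $i\ne l$, and suppose that they satisfy \eqref{eq:S} in $W$. Then $v$ is locally Lipschitz and its zero set has empty interior. The zero set contains a relatively closed set $\Sigma$, of Hausdorff dimension at most $n-2$, with the following property. Near each zero outside $\Sigma$ exactly two components $v_i,v_l$ are nontrivial, and $v_i-v_l$ solves $-\Delta w=\lambda w$ with nonvanishing gradient.
\end{proposition}

We call the zeros outside $\Sigma$ regular. Note that $W\setminus\Sigma$ is connected.

\begin{proposition}[{\cite[Section 3]{HHT}, \cite[Section 8]{TT}}]\label{prop:exist}
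Minimal $k$-partitions exist. For each of them there are nonnegative multiples $u_i$ of the positive first eigenfunctions, not all zero, which satisfy \eqref{eq:S} with $\lambda=\Lk$.
\end{proposition}

Since the zero set has empty interior, no $u_i$ vanishes identically. Then \eqref{eq:S} gives $-\Delta u_i=\lambda u_i$ in $D_i$, so that $\lambda_1(D_i)=\lambda$ for every $i$.

\begin{lemma}[Exchange]\label{lem:exchange}
Every open set $E\subset\Omega$ meets at least $\mathcal N(E,\lambda)$ cells.
\end{lemma}
\begin{proof}
Otherwise we replace the cells meeting $E$, and obtain $k+1$ disjoint open subsets of $\Omega$ with first eigenvalue at most $\lambda$. Passing to components, we may suppose them connected. Then $k$ of them form a minimal partition whose zero set contains the remaining one. This contradicts Propositions \ref{prop:reg} and \ref{prop:exist}.
\end{proof}

The functions $u_i$ and $|u|=\sum u_i$ satisfy $-\Delta w\le\lambda w$ in all of $\R^n$. Testing the equation of $u_i$ with multiples of $u_i$, we find
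\begin{equation}\label{eq:square}
\Delta|u|^2=2|\nabla u|^2-2\lambda|u|^2\qquad\text{in }\R^n .
\end{equation}
We define the stress tensors
\[
T_i=2\nabla u_i\otimes\nabla u_i-(|\nabla u_i|^2-\lambda u_i^2)I,\qquad T=\sum_iT_i ,
\]
and we denote by $\n$ the outer normal.

\begin{lemma}\label{lem:stress}
(i) As $Y$ varies in $C_c^\infty(\Omega,\R^n)$, the vectors $(\int T_i:\nabla Y)_{i=1}^k$ describe exactly the hyperplane of vectors with zero sum. \\
(ii) If $X\in C^1_c(\R^n,\R^n)$ and $X\cdot\n\le0$ on $\partial\Omega$, then $\int T:\nabla X\le0$.
\end{lemma}
\begin{proof}
The tensor $T_i$ is divergence free in $D_i$. If $Y$ is supported near a regular zero between $D_i$ and $D_l$, and $\n_i$ is the outer normal of $D_i$, then
\begin{equation}\label{eq:flux}
\int T_i:\nabla Y=\int_N|\nabla u_i|^2\,Y\cdot\n_i=-\int T_l:\nabla Y .
\end{equation}
Hence $\sum c_iT_i$ is divergence free in the connected set $\Omega\setminus\Sigma$ if and only if all the $c_i$ are equal. Since $T$ is locally bounded and $\Hm(\Sigma)=0$, it is divergence free in $\Omega$. This proves (i).

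Suppose that (ii) fails. By (i) we can add to $X$ a field supported in $\Omega$ so that $\int T_i:\nabla X>0$ for every $i$. The flow $\Psi_t$ of this field maps $\Omega$ into itself for $t\ge0$, and
\[
\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\int|\nabla(u_i\circ\Psi_t^{-1})|^2-\lambda(u_i\circ\Psi_t^{-1})^2=-\int T_i:\nabla X<0 .
\]
Thus $\lambda_1(\Psi_t(D_i))<\lambda$ for all $i$ and small $t>0$, a contradiction.
\end{proof}

From now on we dilate by $\sqrt\lambda$, so that $\lambda=\ell=1$, and we call $O$ the dilated domain. It satisfies the interior and exterior ball conditions with a radius $1/\omega$, where $\omega$ is a constant multiple of $\Lk^{-1/2}$. So $\omega\to0$ as $k\to\infty$, while $\omega\diam O$ is constant. The intrinsic distance in $\Ob$ satisfies $d(x,y)\le\kappa|x-y|$, with $\kappa=\kappa(\Omega)$.

If $x\in\Ob$ and $\omega r\le1/4$, there is $z\in\Ob$ such that
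\begin{equation}\label{eq:star}
|z-x|\le4\omega r^2,\qquad (y-z)\cdot\n(y)\ge0\quad\text{for }y\in\partial O\cap B_r(z).
\end{equation}
Indeed, we take $z=x$ if $\dist(x,\partial O)\ge r$. Otherwise we take $z=x-4\omega r^2\n(b)$, where $b$ is the boundary point nearest to $x$, and we use $(y-x)\cdot\n(y)\ge-\omega|y-x|^2/2$ and $\n(y)\cdot\n(b)\ge1/2$.

We set
\[
\mathrm d\mu=|u|^2\,\mathrm dx,\qquad \mathrm d\nu=(|u|^2+|\nabla u|^2)\,\mathrm dx,\qquad S(x,s)=\sup_{B_s(x)}|u| .
\]
We shall use the local maximum principle for subsolutions without further comment, as well as the Caccioppoli inequality $\nu(B_r(x))\le C(1+r^{-2})\mu(B_{2r}(x))$, which follows from \eqref{eq:square}. Constants never depend on $k$ or on the minimal partition.

\section{Frequency formula and non-degeneracy of the cells}\label{sec:freq}

\begin{lemma}\label{lem:small}
Let $R,M\ge1$ and $\omega R\le2^{-9}$. If $x\in\Ob$ and $\mu(B_{4R}(x))\le M\mu(B_R(x))$, then
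\[
S(x,2s)\le Q\,S(x,s)\qquad\text{for }0<s\le R,
\]
where $Q$ depends only on $n$, $R$ and $M$.
\end{lemma}
\begin{proof}
Let $U(y,t)=e^tu(y)$, and let $h(x,r)$ be the integral of $|U|^2$ over the ball of $\R^{n+1}$ with center $(x,0)$ and radius $r$.

{\bf Step 1.} By \eqref{eq:square} we have $\Delta|U|^2=2|\nabla U|^2$. For a compactly supported field $X=(X',X_{n+1})$, an integration by parts and \eqref{eq:square} give
\[
\int\Big(2\sum_i\nabla U_i\otimes\nabla U_i-|\nabla U|^2I\Big):\nabla X=\int e^{2t}\,T:\nabla_yX' .
\]
The right hand side is nonpositive if $X'\cdot\n\le0$ on $\partial O\times\R$. Let $z$ satisfy \eqref{eq:star}. For balls $B_\rho$ centered at $(z,0)$, $\rho<r$, set $G(\rho)=\int_{B_\rho}|\nabla U|^2$ and $H(\rho)=\int_{\partial B_\rho}|U|^2$. Taking radial fields which point to the center, we obtain for a.e.\ $\rho$
\[
G'\ge\frac{n-1}{\rho}G+2\int_{\partial B_\rho}|\partial_\rho U|^2,\qquad
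G=\int_{\partial B_\rho}U\cdot\partial_\rho U,\qquad H'=\frac n\rho H+2G .
\]
By the Schwarz inequality the frequency $\rho G/H$ is nondecreasing. Hence $\log H$ is a convex function of $\log\rho$. The same holds for $\log h(z,\rho)$, because $h(z,\rho)=\rho\int_0^1H(s\rho)\,\mathrm ds$.

{\bf Step 2.} Let $\beta(r)=\log(h(x,2r)/h(x,r))$ and $r\le R$. We use \eqref{eq:star} with radius $4r$, so that $|z-x|\le\delta r$ with $\delta=64\omega r\le1/8$. By convexity,
\[
\beta(r)\le\log\frac{h(z,(2+\delta)r)}{h(z,(1-\delta)r)}\le(1+C\delta)\log\frac{h(z,(4-\delta)r)}{h(z,(2+\delta)r)}\le(1+C\delta)\beta(2r).
\]
The errors are summable over dyadic radii, so $\beta(2^{-j}R)\le C\beta(2R)$ for $j\ge0$. The assumption bounds $\beta(2R)$ in terms of $n,R,M$. Since $|U|$ is subharmonic, we conclude that
\[
S(x,2s)^2\le Cs^{-n-1}h(x,4s)\le C's^{-n-1}h(x,s)\le C''S(x,s)^2 .\qedhere
\]
\end{proof}

The next lemma says that a cell which is present in a ball carries a definite part of the mass.

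\begin{lemma}\label{lem:clean}
Let $x\in D_i$. Suppose that $S(y,2s)\le QS(y,s)$ for all $y\in D_i\cap B_1(x)$ and $0<s\le1$. Then, with $c=c(n,Q)>0$,
\[
\int_{B_{2s}(x)}u_i^2\ge c\,s^nS(x,s)^2\qquad\text{for }0<s\le1 .
\]
\end{lemma}
\begin{proof}
Let $y\in D_i\cap B_1(x)$ and $\tau\le1$. The mean of $|u|^2$ on $B_\tau(y)$ is at least $cS(y,\tau/2)^2$, hence at least $2\theta S(y,\tau)^2$ for some $\theta=\theta(n,Q)\in(0,1)$. Therefore
\begin{equation}\label{eq:fraction}
\big|\{|u|^2>\theta S(y,\tau)^2\}\cap B_\tau(y)\big|\ge\theta|B_\tau| .
\end{equation}
Let $m=2^l$ be a large integer, depending on $n$ and $Q$, and let $\eps=\sqrt\theta\,Q^{-l-2}<1$. Suppose that, for some $s\le1$,
\begin{equation}\label{eq:tiny}
\sup_{B_s(x)}u_i\le\eps S(x,s).
\end{equation}
Let $\tau=s/(2m)$, and let $y\in D_i$ satisfy $B_\tau(y)\subset B_s(x)$. Then $S(x,s)\le S(y,2s)\le Q^{l+2}S(y,\tau)$. So $u_i\le\sqrt\theta S(y,\tau)$ in $B_\tau(y)$, and $u_i$ vanishes on the set in \eqref{eq:fraction}. The mean value inequality gives
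\[
u_i(y)\le(1+C\tau^2)(1-\theta)\sup_{B_\tau(y)}u_i\le(1-\theta/2)\sup_{B_\tau(y)}u_i
\]
if $m$ is large. We iterate $m$ times and require $(1-\theta/2)^m\le1/Q$. We obtain $\sup_{B_{s/2}(x)}u_i\le\eps S(x,s)/Q\le\eps S(x,s/2)$.

Thus \eqref{eq:tiny} holds at all the radii $2^{-j}s$. This is absurd, since $u_i=|u|$ near $x$. Hence \eqref{eq:tiny} never holds, and the local maximum principle for $u_i$ gives the statement.
\end{proof}

\section{Ellipticity of the stress and proof of Theorem \ref{thm:doubling}}\label{sec:doubling}

\subsection{No direction of invariance}

\begin{proposition}\label{prop:P}
There exist $\omega_0,C>0$, depending only on $n$, such that if $\omega\le\omega_0$ then
\begin{equation}\label{eq:P}
\nu(B_1(y))\le C\int_{\R^n}e^{-|x-y|}\,|\partial_\xi u(x)|^2\,\mathrm dx
\end{equation}
for every $y\in\R^n$ and every unit vector $\xi$.
\end{proposition}
\begin{proof}
{\bf Step 1.} Let $x_0$ be a maximum point of $x\mapsto e^{-|x-y|}\mu(B_1(x))$. After a translation and a normalization, $x_0=0$ and $\mu(B_1)=1$. Then
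\[
\mu(B_1(x))\le e^{|x|}\quad\text{for all }x,\qquad \nu(B_1(y))\le C\mu(B_2(y))\le Ce^{-|y|}.
\]
It is therefore enough to find $L',\tau>0$, depending only on $n$, such that $\|\partial_\xi u\|_{L^2(B_{L'})}>\tau$.

Let $\rho_0$ be the radius of the ball with first eigenvalue $1$. Set $\rho=2\rho_0+1$, $R=\rho+2$ and $L'=L+5R$, with $L$ to be chosen. Suppose that $\|\partial_\xi u\|_{L^2(B_{L'})}\le\tau$. Then
\begin{equation}\label{eq:translate}
\|u(\cdot+t\xi)-u\|_{L^2(B_{5R})}\le L\tau\qquad\text{for }0\le t\le L .
\end{equation}

{\bf Step 2.} If $L\tau\le1/2$, then $\mu(B_1(t\xi))\ge1/4$ and $\mu(B_{5R}(t\xi))\le M$ for $0\le t\le L$, with $M=M(n)$. So Lemma \ref{lem:small} applies at every point of $\Ob\cap B_{\rho+1}(t\xi)$, with $Q=Q(n)$. By Lemma \ref{lem:clean}, each cell which meets $B_\rho(t\xi)$ satisfies
\[
\|u_i\|_{L^2(B_{5R}(t\xi))}\ge c_1,\qquad c_1=c_1(n)\in(0,1).
\]
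If $L\tau\le c_1/2$, then \eqref{eq:translate} gives $\|u_i\|_{L^2(B_{5R})}\ge c_1/2$. Hence the tube $E=O\cap\bigcup_{0\le t\le L}B_\rho(t\xi)$ meets at most $m=\lfloor4M/c_1^2\rfloor$ cells. This number does not depend on $L$.

{\bf Step 3.} Each ball $B_1(t\xi)$ has positive mass, so it meets $O$. By the interior ball condition, $O\cap B_\rho(t\xi)$ contains a ball of radius $\rho_0$. We choose $L=2\rho m$ and $\tau=c_1/(2L)$. Then $E$ contains $m+1$ disjoint balls of radius $\rho_0$, which contradicts Lemma \ref{lem:exchange}.
\end{proof}

\subsection{Blow-down}

\begin{lemma}\label{lem:down}
Fix $K\ge1$. Consider a sequence of minimal partitions, with points $x\in\Ob$, radii $r$ and numbers $\mathfrak m>0$, such that $r\to\infty$, $\omega r\to0$ and
\begin{equation}\label{eq:growth}
\nu(B_r(y))\le\mathfrak m\,K^{1+|y-x|/r}\qquad\text{for all }y\in\R^n .
\end{equation}
Let $\nu^r$ and $T^r$ be the images of the measures $\nu/\mathfrak m$ and $T\,\mathrm dy/\mathfrak m$ under $y\mapsto(y-x)/r$. Along a subsequence, $\nu^r\rightharpoonup\nu_\infty$ and $T^r\rightharpoonup2A\nu_\infty$, where $A$ is symmetric and
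\begin{equation}\label{eq:elliptic}
A\ge cI,\qquad\tr A\le1,\qquad\nu_\infty(\overline{B_2})\le C_0\,\nu_\infty(B_{1/2}).
\end{equation}
The constants $c>0$ and $C_0\ge1$ depend only on $n$.
\end{lemma}
\begin{proof}
We take $x=0$. By \eqref{eq:growth} we may suppose that $\nu^r$ converges. We may also suppose that the rescaled measures $\sum_i\nabla u_i\otimes\nabla u_i\,\mathrm dy/\mathfrak m$ converge to a limit $A\nu_\infty$, with $\tr A\le1$. By \eqref{eq:square},
\[
T=2\sum_i\nabla u_i\otimes\nabla u_i-\tfrac12(\Delta|u|^2)I .
\]
After rescaling, the last term is $O(r^{-2})$ against smooth test functions. So $T^r\rightharpoonup2A\nu_\infty$.

Next we multiply \eqref{eq:P} by $\psi(y/r)$, with $\psi\ge0$ continuous and compactly supported, and integrate in $y$. The rescaled kernels concentrate at the origin. Their tails decay like $e^{-r|\cdot|}$ and are negligible by \eqref{eq:growth}. We obtain $\int\psi\dnu_\infty\le C\int\psi\,A\xi\cdot\xi\dnu_\infty$ for every unit vector $\xi$. Hence $A\ge cI$.

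Finally let $\varphi(y)=(9-|y|^2)_+^m$, where $m\ge3$ and $(m-1)c\ge20$. Let $z$ be given by \eqref{eq:star} with radius $3r$, so that $z/r\to0$. Lemma \ref{lem:stress} (ii) applies to $X(y)=\nabla\varphi((y-z)/r)$. In the limit it gives $\int A:D^2\varphi\dnu_\infty\le0$. Now
\[
A:D^2\varphi\ge2m(9-|y|^2)_+^{m-2}\big(2(m-1)c|y|^2-9\big),
\]
and the last factor is at least $1$ for $|y|\ge1/2$. This proves the last inequality in \eqref{eq:elliptic}, with $C_0=1+9^{m-1}$.
\end{proof}

Arguing by contradiction, we deduce that for every $K$ there is $r_K\ge1$ with the following property. If $r_K\le r\le1/(r_K\omega)$, $x\in\Ob$ and \eqref{eq:growth} holds, then
\begin{equation}\label{eq:onestep}
\nu(B_{2r}(x))\le C_0\,\nu(B_r(x))+\mathfrak m/2 .
\end{equation}
It is essential that $C_0$ does not depend on $K$.

\subsection{Proof of Theorem \ref{thm:doubling}}

Let $b=4C_0$, fix $x_0\in\Ob$ and $r>0$, and let $x_*$ maximize
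\[
y\mapsto b^{-d(y,x_0)/r}\,\nu(B_r(y))
\]
on $\Ob$. Set $\mathfrak m=\nu(B_r(x_*))>0$. Then $\nu(B_r(y))\le\mathfrak m\,b^{d(y,x_*)/r}$ for $y\in\Ob$. By a covering argument, \eqref{eq:growth} holds at every $x\in\Ob$ with $d(x,x_*)\le r$, for $K=C(n)b^{1+\kappa}$. From now on we suppose that $r_K\le r\le1/(r_K\omega)$.

If $d(x_*,x_0)\ge r$, let $x$ be the point at distance $r$ from $x_*$ on a shortest path to $x_0$. By maximality, $\nu(B_r(x))\le\mathfrak m/b$. Since $B_r(x_*)\subset B_{2r}(x)$, inequality \eqref{eq:onestep} gives $\mathfrak m\le3\mathfrak m/4$, which is absurd.

Hence $d(x_*,x_0)<r$. Then \eqref{eq:onestep} at $x_0$ gives $\mathfrak m\le2C_0\nu(B_r(x_0))$. By maximality again,
\[
\nu(B_r(y))\le2C_0\,b^{d(y,x_0)/r}\,\nu(B_r(x_0))\qquad\text{for all }y,x_0\in\Ob .
\]
So $\nu$ is doubling for radii between $r_K$ and $1/(r_K\omega)$, a nonempty range when $k$ is large. It is also doubling for larger radii, because $1/(r_K\omega)$ is a fixed fraction of $\diam O$.

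By the Caccioppoli inequality, $\mu(B_{4R}(x))\le C\mu(B_R(x))$ for all $R\ge2r_K$ and $x\in\Ob$. For $s\le2r_K$ we use Lemma \ref{lem:small} with $R=2r_K$:
\[
\mu(B_{2s}(x))\le Cs^nS(x,2s)^2\le Cs^nS(x,s/2)^2\le C\mu(B_s(x)).\eqno\qed
\]

\medskip
In the rest of the paper $k$ is large and constants may depend on $\Omega$. For centers in $\Ob$, the function $S$ is doubling for radii below any fixed bound, and $\nu$ is doubling for radii above any fixed bound. Lemma \ref{lem:clean} now holds at every point of every cell. In particular
\begin{equation}\label{eq:share}
\nu(D_i\cap B_2(y))\ge\int_{B_2(y)}u_i^2\ge c\,\nu(B_8(y))\qquad\text{for }y\in D_i .
\end{equation}

\section{Blow-up and measure of the interface}\label{sec:blowup}

\begin{proof}[Proof of Theorem \ref{thm:cells} (ii)]
By \eqref{eq:share}, each cell which meets $B_1(x)$ carries a fixed fraction of $\nu(B_3(x))$.
\end{proof}

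Consider a sequence of minimal partitions with $k\to\infty$, with points $x\in\Ob$ and radii $s\in(0,1]$. We rescale the domain and the cells by $y\mapsto(y-x)/s$, and set
\[
v^k(y)=u(x+sy)/S(x,s).
\]
A bounded number of cells meet $B_4$, and $v^k$ is bounded in $L^\infty(B_4)\cap H^1(B_4)$. We relabel the cells and pass to a subsequence. Then $v^k\to v=(v_1,\dots,v_m)$ in $L^2(B_4)$ and $s^2$ converges to some $\lambda_\infty$. The domains converge locally to a set $H$, which is either $\R^n$ or an open half-space with $0\in\overline H$.

\begin{lemma}\label{lem:up}
If the $i$-th cell meets $B_2$ along the sequence, then $v_i\not\equiv0$ in $B_3$. Moreover there is a relatively closed set $\Sigma\subset\overline H\cap B_4$, of dimension at most $n-2$, such that each $y\in(\overline H\cap B_4)\setminus\Sigma$ is the center of a ball $B$ with one of the following properties for large $k$.
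\begin{itemize}
\item[(a)] One cell contains the whole part of the domain which lies in $B$. This happens when $v(y)\ne0$ or $y\in\partial H$.
\item[(b)] The ball $B$ lies in the domain and meets exactly two cells $i,l$. The functions $v_i^k-v_l^k$ converge in $C^1(\overline B)$ to $v_i-v_l$, which vanishes at $y$ and has no critical point.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:clean} and the doubling property, a cell which meets a ball $B_\tau(y)$, with $B_{3\tau}(y)\subset B_4$, satisfies $\int_{B_{3\tau}(y)}(v_i^k)^2\ge c(\tau)$. This gives the first statement and shows that $v\not\equiv0$. It also shows that if $v_i\equiv0$ near $y$, then the $i$-th cell avoids a fixed neighborhood of $y$ for large $k$.

The limit satisfies \eqref{eq:S} in $H\cap B_4$, with $\lambda=\lambda_\infty$, and vanishes outside $H$. If $\partial H$ meets $B_4$, we add as new components the mirror images $v_i^*$ of the $v_i$. The new system satisfies \eqref{eq:S} in the union of $\overline H\cap B_4$ and its mirror image. Indeed, $(\Delta+\lambda_\infty)v_i$ is a nonnegative measure. If $g_i$ is its restriction to $\partial H$, the restriction to $\partial H$ of
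\[
(\Delta+\lambda_\infty)\Big(v_i-\sum_{l\ne i}v_l-\sum_lv_l^*\Big)
\]
is $-2\sum_{l\ne i}g_l\le0$.

Let $\Sigma$ be given by Proposition \ref{prop:reg}. Near a point of $\partial H\setminus\Sigma$, the two nontrivial components are $v_i$ and $v_i^*$ for some $i$, by symmetry. So, in the cases listed in (a), only one cell is present near $y$. By \eqref{eq:S} the corresponding $v_i^k$ is a nonnegative solution there, and it is positive by the strong maximum principle.

In the remaining case $y$ is a regular zero in $H$, and only two cells are present. By \eqref{eq:S} the difference $v_i^k-v_l^k$ is a solution near $y$, and (b) follows from elliptic estimates.
\end{proof}

\begin{proof}[Proof of the inner ball property in Theorem \ref{thm:cells} (i)]
Suppose that the inradii of a sequence of cells tend to zero, with $k\to\infty$. We blow up at points of these cells, with $s=1$. The limit component is positive at some point, and (a) gives a contradiction.
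\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:cells} (iii)]
We claim that the following holds for suitable $k_0$ and $C$, for all $x\in\Ob$ and $s\le1$. Up to a set of $\Hm$-measure at most $Cs^{n-1}$, the set $N\cap B_s(x)$ is covered by finitely many balls centered in $\Ob$, with radii $s_l$ such that
\[
s_l\le s/2,\qquad\sum_ls_l^{n-1}\le s^{n-1}/2 .
\]
If not, we blow up a sequence of counterexamples with $k\to\infty$ and $C\to\infty$. We cover $\Sigma\cap\overline{B_1}$ by finitely many open balls with radii $\tau_l\le1/4$ and $\sum(2\tau_l)^{n-1}\le1/2$. Those which meet the domain can be centered in it by doubling their radii. The rest of $\overline H\cap\overline{B_1}$ is compact, and we cover it by finitely many balls of type (a) or (b). In these balls the rescaled interface has bounded measure. This is a contradiction, and the claim is proved.

We now apply the claim repeatedly to the small balls. The points which are covered at every generation form an $\Hm$-null set. Hence $\Hm(N\cap B_1(x))\le2C$. Covering $O\cap B_r(x)$ by unit balls, we obtain the upper bound.
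\end{proof}

\section{Second variation and diameter of the cells}\label{sec:diam}

We fix a cell, say $D_1$. For a bounded measurable function $f$ and an open set $B$, we define
\begin{gather*}
\Phi(f;B)=\sup\Big\{\int fT:\nabla X\ :\ X\in C_c^\infty(B\cap O,\R^n),\ \int|\nabla X|^2\dnu\le1\Big\},\\
V(f;B)=\inf_{c\in\R}\int_B|f-c|^2\dnu .
\end{gather*}
We think of $f$ as a change of pressure, and of $\Phi$ as the size of the resulting force. Adding a constant to $f$ does not change $\Phi$, and $\Phi(f;B)^2\le CV(f;B)$. For disjoint sets $B_l$ we have $\sum_l\Phi(f;B_l)^2\le\Phi(f;O)^2$.

For $r\ge1$, let $\Lambda_r$ be a maximal $r$-separated subset of $\Ob$, and let
\[
I_r(f;B)=\int_B\frac1{\nu(B_r(y))}\int_{B_r(y)}|f(y)-f(y')|^2\dnu(y')\dnu(y),\qquad I_r(f)=I_r(f;O).
\]
Two points of $\Ob$ at distance less than $2r$ are joined by a chain of a bounded number of balls of radius $r/4$ centered in $\Ob$. Comparing the means of $f$ along the chain and using the doubling of $\nu$, we get $I_{2r}(f)\le CI_r(f)$. It follows that
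\begin{equation}\label{eq:IV}
cI_r(f)\le\sum_{x\in\Lambda_r}V(f;B_{2r}(x))\le\sum_{x\in\Lambda_r}V(f;B_{4r}(x))\le CI_r(f).
\end{equation}
Fix $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}$. Let $M_rf(y)$ be the mean of $f$ with respect to $\zeta((y-y')/r)\dnu(y')$. By the doubling property,
\begin{equation}\label{eq:mollify}
\int_B\big(|f-M_rf|^2+r^2|\nabla M_rf|^2\big)\dnu\le CI_r(f;B).
\end{equation}
Finally, for a Lipschitz function $\eta$ on $\R^n$, we set
\[
\mathcal E(\eta)=\sum_{x\in\Lambda_1,\ B_3(x)\cap D_1\ne\emptyset}\nu(B_3(x))\,\|\nabla\eta\|_{L^\infty(B_3(x))}^2 .
\]
Our aim is the uniform Poincar\'e inequality $V(\eta;D_1)\le C\mathcal E(\eta)$.

\subsection{Extension to a pressure field}

\begin{lemma}\label{lem:pressure}
For every Lipschitz function $\eta$ there is a function $f$, equal to $\eta$ on $D_1$ and constant on each other cell, such that
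\[
\Phi(f;O)^2+I_1(f)\le C\mathcal E(\eta).
\]
\end{lemma}
\begin{proof}
{\bf Step 1.} The second variation. Let $\mathcal X$ be the space of fields $X\in C_c^\infty(O,\R^n)$ with $\int T_i:\nabla X=0$ for every $i$. For $X\in\mathcal X$ and $Y\in C_c^\infty(O,\R^n)$, let $\Psi_t=\mathrm{id}+tX+t^2Y$. Set $w_1=(1+t\eta)u_1$, and $w_i=u_i$ for $i\ge2$. We write $q(w)=\int|\nabla w|^2-w^2$.

The equation of $u_1$ gives $q(w_1)=t^2\int u_1^2|\nabla\eta|^2$. The stress tensor of $w_1$ is $T_1+t(2\eta T_1+G)+O(t^2)$, with $|G|\le Cu_1|\nabla u_1||\nabla\eta|$. Changing variables and expanding, we find
\[
q(w_i\circ\Psi_t^{-1})=t^2\Big(b_i-\int T_i:\nabla Y\Big)+O(t^3),
\]
where the numbers $b_i$ do not depend on $Y$, and
\[
\sum_ib_i\le-2\int\eta T_1:\nabla X+C\int|\nabla X|^2\dnu+C\int_{D_1}|\nabla\eta|^2\dnu .
\]
If $\sum b_i<0$, then by Lemma \ref{lem:stress} (i) we can choose $Y$ so that all the coefficients of $t^2$ are negative. This contradicts minimality. So $\sum b_i\ge0$. Replacing $X$ by its multiples, we obtain
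\[
\Big|\int\eta T_1:\nabla X\Big|\le C\mathcal E(\eta)^{1/2}\,\|\nabla X\|_{L^2(\nu)}\qquad\text{for }X\in\mathcal X .
\]
By the Hahn--Banach theorem, this functional extends from $\mathcal X$ to all test fields with the same bound. The extension differs from $\int\eta T_1:\nabla X$ by a combination $\sum c_i\int T_i:\nabla X$. Since $T$ is divergence free, we may take $c_1=0$. Setting $f=\eta$ on $D_1$ and $f=c_i$ on $D_i$, we have $\Phi(f;O)^2\le C\mathcal E(\eta)$.

{\bf Step 2.} We claim that, if $g$ is constant on each cell and $x\in\Ob$, then
\begin{equation}\label{eq:unit}
\nu(B_2(x))\,\big(\osc_{B_2(x)}g\big)^2\le C\Phi(g;B_3(x))^2,
\end{equation}
where the oscillation is taken over the cells. If not, we blow up a sequence of counterexamples with $s=1$ and $k\to\infty$. The cells which meet $B_2$ have nontrivial limits in $B_3$. Since $(H\cap B_3)\setminus\Sigma$ is connected, any two of them are joined by a finite chain of cells, in which consecutive ones meet at a point of type (b). Near such a point we test with a fixed field. By \eqref{eq:flux} and the $C^1$ convergence, the two values of $g$ differ by at most $C\Phi(g;B_3)$. As the normalized masses $\nu(B_3)$ are bounded, this is a contradiction.

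We apply \eqref{eq:unit} to the function $g$ obtained from $f$ by replacing $\eta$ with the constant $\eta(x)$. In $B_3(x)$ we have $|f-g|\le3\|\nabla\eta\|_{L^\infty(B_3(x))}\mathbf 1_{D_1}$. Summing over $x\in\Lambda_1$ and using \eqref{eq:IV}, we get $I_1(f)\le C\Phi(f;O)^2+C\mathcal E(\eta)$.
\end{proof}

\subsection{A pressure field in equilibrium is almost constant}

\begin{lemma}\label{lem:ehrling}
For every $\eps>0$ there is an integer $J$ with the following property. If $2^{J+1}\le R\le1/(J\omega)$, $x\in\Ob$ and $f$ is bounded, then, with $B=B_{4R}(x)$,
\[
V(f;B_{2R}(x))\le\eps V(f;B)+\eps\sum_{l=0}^J2^{4l/3}I_{2^{-l}R}(f;B)+J\,\Phi(f;B)^2 .
\]
\end{lemma}
\begin{proof}
Suppose that this fails for some $\eps$ and for $J\to\infty$. We rescale as in Lemma \ref{lem:down}, with $r=R$ and $\mathfrak m=\nu(B_R(x))$; condition \eqref{eq:growth} follows from the doubling property. The domains converge to a set $H$ as in Section \ref{sec:blowup}. The limit $\nu_\infty$ is a doubling measure on $\overline H$, and so $\nu_\infty(\partial H)=0$.

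In the rescaled variables we normalize $f=f_J$ so that $V(f_J;B_2)=1$, and subtract its mean on $B_4$. Then
\[
\int_{B_4}f_J^2\dnu^R\le\frac1\eps,\qquad I_{2^{-l}}(f_J;B_4)\le\frac{2^{-4l/3}}\eps\quad(l\le J),\qquad\Phi(f_J;B_4)\to0 .
\]
Along a subsequence, $f_J\nu^R\rightharpoonup F\nu_\infty$ in $B_4$, with $F\in L^2(\nu_\infty)$. For fixed $r=2^{-l}$, $l\ge1$, the smooth functions $M_rf_J$ converge in $C^1$, near $\overline H\cap\overline{B_3}$, to the corresponding mean $F_r$ of $F$. By \eqref{eq:mollify},
\[
\limsup_J\|f_J-M_rf_J\|_{L^2(B_3,\nu^R)}\le Cr^{2/3}.
\]
By \eqref{eq:mollify} and lower semicontinuity, also
\[
\|F-F_r\|_{L^2(B_3,\nu_\infty)}+r\|\nabla F_r\|_{L^2(B_3,\nu_\infty)}\le Cr^{2/3}.
\]
We can therefore pass to the limit by replacing $f_J$ with $M_rf_J$ and then letting $r\to0$. This has two consequences. First, $\inf_c\int_{B_3}|F-c|^2\dnu_\infty\ge1$. Second, $f_JT^R\rightharpoonup2FA\nu_\infty$ in $B_3$.

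Since $\Phi(f_J;B_4)\to0$, both $A\nu_\infty$ and $FA\nu_\infty$ are divergence free in $H\cap B_3$. By \eqref{eq:elliptic} and Lemma \ref{lem:constancy}, $F$ is constant there. This contradicts the first consequence.
\end{proof}

\begin{lemma}\label{lem:poincare}
We have $V(\eta;D_1)\le C\mathcal E(\eta)$ for every Lipschitz function $\eta$.
\end{lemma}
\begin{proof}
Let $f$ be given by Lemma \ref{lem:pressure}. We sum the inequality of Lemma \ref{lem:ehrling} over $x\in\Lambda_R$. The balls $B_{4R}(x)$ split into a bounded number of disjoint families. By \eqref{eq:IV},
\[
I_R(f)\le C\eps\sum_{l=0}^J2^{4l/3}I_{2^{-l}R}(f)+CJ\,\Phi(f;O)^2,
\]
with $C$ independent of $\eps$. Let $Z$ be the maximum of $r^{-3/2}I_r(f)$ over dyadic $r$ with $1\le r\le1/(J\omega)$. The series $\sum_l2^{4l/3-3l/2}$ converges. So we can fix $\eps$, and then $J$, in such a way that
\[
R^{-3/2}I_R(f)\le Z/2+CJ\,\Phi(f;O)^2
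\]
for all such dyadic $R\ge2^{J+1}$. For the smaller radii we have $I_R(f)\le C^{J+1}I_1(f)$. Therefore $Z\le C\mathcal E(\eta)$, that is,
\begin{equation}\label{eq:sublinear}
I_R(f)\le CR^{3/2}\,\mathcal E(\eta)\qquad\text{for dyadic }R,\ 1\le R\le1/(J\omega).
\end{equation}

Let $R\ge16$, and let $\tilde\eta$ be a Lipschitz function equal to $M_Rf$ within distance $3$ of $\Ob$. For $x\in\Lambda_1$, the doubling property gives
\[
\|\nabla\tilde\eta\|_{L^\infty(B_3(x))}^2\le\frac{C\,V(f;B_{2R}(x))}{R^2\,\nu(B_{2R}(x))}.
\]
We group the points of $\Lambda_1$ around those of $\Lambda_R$, and use \eqref{eq:IV} and \eqref{eq:sublinear}. We obtain
\[
\mathcal E(\tilde\eta)\le CR^{-2}I_R(f)\le CR^{-1/2}\mathcal E(\eta).
\]
We now fix $R$ so large that $\mathcal E(\tilde\eta)\le\mathcal E(\eta)/4$; this $R$ is admissible for large $k$. Since $f=\eta$ on $D_1$, estimates \eqref{eq:mollify} and \eqref{eq:sublinear} give $\int_{D_1}|\eta-\tilde\eta|^2\dnu\le C\mathcal E(\eta)$.

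Let $P$ be the best constant in $V(\eta;D_1)^{1/2}\le P\,\mathcal E(\eta)^{1/2}$. It is finite, because the balls in the definition of $\mathcal E$ are finite in number and their union is a connected set containing $D_1$. The last two estimates give $P\le C+P/2$, so $P\le2C$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:cells}}

Let $\delta=\diam D_1$. We choose the coordinate $y_1$ along a diameter, and in such a way that $0$ is a median of $y_1$ for the measure $\nu$ restricted to $D_1$. Let $g$ be the positive or the negative part of $y_1$. We apply Lemma \ref{lem:poincare} to a function $\eta$ equal to $e^{\eps g}-1$ near $\Ob$, with $\eps\le1$. Since $\eta$ vanishes on at least half of the mass, \eqref{eq:share} gives
\[
\int_{D_1}\eta^2\dnu\le CV(\eta;D_1)\le C\mathcal E(\eta)\le C\eps^2\int_{D_1}e^{2\eps g}\dnu .
\]
For a fixed small $\eps$ it follows that $\int_{D_1}e^{2\eps|y_1|}\dnu\le8\nu(D_1)$.

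There is $y\in D_1$ with $|y_1|\ge\delta/3$. By the doubling property and \eqref{eq:share}, for a fixed exponent $p$,
\[
\nu(D_1)\le\nu(B_{\delta+1}(y))\le C(1+\delta)^p\,\nu(D_1\cap B_2(y))\le C(1+\delta)^pe^{-2\eps\delta/3}\,\nu(D_1).
\]
Hence $\delta\le C$. This completes the proof of (i).

It remains to prove the lower bound in (iii). For $C\le r\le\diam O$, the set $O\cap B_r(x)$ contains a ball of radius $cr$. By (i), and since $|N|=0$, this ball contains the closures of at least $c'r^n$ cells. The boundary of each of them lies in $N$, and has measure at least $c$ by the isoperimetric inequality. By (ii), each point belongs to a bounded number of these boundaries. \qed

\section{Counting cells and poles}\label{sec:count}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
By scaling we take $\lambda=1$. Let $e(E)$ be the volume of $\{\dist(\cdot,\partial E)<1\}$. Then $\partial E$ is covered by $C(n)e(E)$ unit balls.

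We use as a reference the minimal $k$-partitions of the unit ball. After dilation they are partitions of $O=B_{R_k}$, with $R_k\to\infty$. The ratios $k/|B_{R_k}|$ lie between two positive constants, and we let $\gamma_n$ be their limit along a subsequence.

Choose a point $p_i$ in each cell. Let $E\subset B_\rho$. For $|t|<R_k-\rho$, let $P(t)$ be the number of points $p_i$ in $E+t$. By Theorem \ref{thm:cells} (ii), at most $C_ne(E)$ cells meet $\partial E+t$. The number of cells contained in $E+t$ is at most $\mathcal N(E,1)$, by definition. The number of cells meeting $E+t$ is at least $\mathcal N(E,1)$, by Lemma \ref{lem:exchange}. Since cells are connected,
\[
|\mathcal N(E,1)-P(t)|\le C_ne(E).
\]
We average over $t$. Each $p_i\in B_{R_k-2\rho}$ contributes $|E|$ to $\int P(t)\,\mathrm dt$. The other points contribute at most $|E|$, and their number is $O(R_k^{n-1})$. So the average of $P$ tends to $\gamma_n|E|$, and \eqref{eq:weyl} follows.

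For any bounded open $\Omega$, we have $\mathcal N(\Omega,\lambda)\ge k$ if $\lambda>\Lk$, and $\mathcal N(\Omega,\lambda)<k$ if $\lambda<\Lk$. For a Lipschitz domain, \eqref{eq:weyl} then gives $k=\gamma_n|\Omega|\Lk^{n/2}+O(\Lk^{(n-1)/2})$. This is the stated expansion.

Finally, in a minimal partition of $O$, the number of cells meeting $E\subset O$ lies between $\mathcal N(E,1)$ and $\mathcal N(E,1)+Ce(E)$, by the same two comparisons.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poles}]
For the lower bound it is enough to show that, for a fixed large $R$, every disk $B_R(x)\subset O$ contains a pole. Suppose that it does not. Let $q(w)=\int|(i\nabla+A_X)w|^2-|w|^2$.

In $B_R(x)$ the operator is gauge equivalent to the Laplacian. By Weyl's law, $q$ is negative on a space of functions supported in $\overline{B_{R-1}(x)}$, of dimension $m_1=(1/4+o(1))R^2$. The Faber--Krahn inequality gives $\pi\gamma_2\le j_{0,1}^{-2}<1/4$. So, by Theorem \ref{thm:weyl}, the number $m_2$ of cells meeting $B_R(x)$ is less than $m_1$ when $R$ is large.

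We add to this space the restrictions of the eigenfunction to the other $k-m_2$ cells. We obtain a space of dimension greater than $k$ on which $q\le0$. By Theorem \ref{thm:magnetic}, fewer than $k$ eigenvalues are below $1$. Hence the space contains a nonzero $w$ orthogonal to the corresponding eigenfunctions, and $w$ is an eigenfunction with eigenvalue $1$. But $w$ vanishes in $B_R(x)\setminus\overline{B_{R-1}(x)}$, which contradicts unique continuation.

For the upper bound, consider the plane graph formed by the boundaries of the cells which meet $B_r(x)$. By Theorem \ref{thm:cells} it lies in $B_{r+C}(x)$. Each bounded face contains a cell, so there are at most $Cr^2$ faces. No vertex has degree one, and each pole in $B_r(x)$ has degree at least three. Euler's formula bounds the number of these poles by twice the number of faces.
\end{proof}

\appendix

\section{A constancy lemma for divergence free tensors}\label{app}

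We recall a theorem of Fabes and Stroock \cite{FS}. Let $(a_{ij})$ be smooth, symmetric and uniformly elliptic, and let $w\ge0$ solve $\sum\partial_i\partial_j(a_{ij}w)=0$. Then
\begin{equation}\label{eq:RH}
\Big(\frac1{|B|}\int_Bw^{\frac n{n-1}}\Big)^{\frac{n-1}n}\le\frac C{|B|}\int_Bw
\end{equation}
for every ball $B$ whose double lies in the domain. The constant depends only on $n$ and on the ellipticity.

\begin{lemma}\label{lem:constancy}
Let $W\subset\R^n$ be open and connected, and let $\nu$ be a finite measure on $W$. Let $A$ be a measurable symmetric matrix field with $cI\le A\le I$, and let $F\in L^2(\nu)$. Suppose that $A\nu$ and $FA\nu$ are divergence free. Suppose also that, along a sequence $r\to0$, there are smooth functions $F_r$ with
\[
\|F-F_r\|_{L^2(\nu)}+r\|\nabla F_r\|_{L^2(\nu)}\le Cr^{2/3}.
\]
Then $F$ is constant $\nu$-almost everywhere.
\end{lemma}
\begin{proof}
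Let $\theta$ be smooth, with $\theta'$ and $\theta''$ bounded. Let $X$ be a test field and $Y=\theta'(F_r)X$. We test $A\nu$ with $\theta(F_r)X$ and with $F_rY$, and we test $FA\nu$ with $Y$. This gives
\[
\int\theta(F_r)A:\nabla X\dnu=-\int A\nabla F_r\cdot Y\dnu=\int(F_r-F)A:\nabla Y\dnu .
\]
The last term is $O(r^{2/3}\cdot r^{-1/3})$ and tends to zero. So $\theta(F)A\nu$ is divergence free. By dominated convergence, so are $\mathbf 1_{\{F>t\}}A\nu$ and $\mathbf 1_{\{F\le t\}}A\nu$, for every $t$.

Let $\sigma$ be one of these two measures. We mollify it and add a small multiple of the identity. The result is smooth and divergence free, and its quotient by its trace is uniformly elliptic. So its trace satisfies \eqref{eq:RH}. In the limit, $\tr\sigma$ has a density $w$ which satisfies \eqref{eq:RH}.

By H\"older's inequality, $\{w>0\}$ occupies a fixed fraction of each admissible ball on which $w\not\equiv0$. Hence $w$ vanishes near every density point of $\{w=0\}$. Moreover, if $w$ vanishes on a small ball, it vanishes on a concentric ball which is larger by a fixed factor. Since $W$ is connected, either $w\equiv0$ or $w>0$ almost everywhere.

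The two measures are mutually singular, so one of them is zero. As $t$ is arbitrary, $F$ is constant.
\end{proof}

\end{document}
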